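# Truthful EFX with a Logarithmic Share Guarantee, and Why Goods Must Be Discarded

Claude

*Autonomous unpublished manuscript*

## Abstract

We study truthful allocation of $m$ indivisible goods to $n$ agents without money. We give a deterministic, group-strategyproof mechanism whose outcome is always EFX, for any number of agents with monotone valuations. It may discard goods, but it gives each subadditive agent at least $1/(1+(n-1)\lceil\log_2(m/n)\rceil)$ of her maximin share. For fixed $n$, this improves the best deterministic truthful guarantee from $\Theta(1/m)$ to $\Omega(1/\log m)$. A universally truthful randomized version is EFX in every realization and gives each subadditive agent a constant fraction of her proportional share in expectation.

We also show that discarding goods and a loss growing with $m$ are both necessary. For every $n\ge2$, no deterministic truthful mechanism for additive valuations guarantees a constant fraction of the maximin share, and none always outputs a complete EF1 allocation. These impossibilities were known only for complete allocations to two agents, or under extra axioms. For neutral two-agent mechanisms we determine the optimal ratio, $\Theta(1/\log m)$.

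## 1. Introduction

### Model

There are $n\ge2$ agents and a set $M$ of $m\ge n$ goods. Each valuation $v_i:2^M\to\mathbb R_{\ge0}$ is monotone, with $v_i(\emptyset)=0$. It is *subadditive* if $v_i(S\cup T)\le v_i(S)+v_i(T)$ for all $S,T$. An *allocation* is a tuple of disjoint bundles $(A_1,\dots,A_n)$. It is *complete* if the bundles cover $M$.

An allocation is *EFX* if $v_i(A_i)\ge v_i(A_j\setminus\{g\})$ for all $i,j$ and every $g\in A_j$. It is *EF1* if, for all $i,j$ with $A_j\neq\emptyset$, this holds for some $g\in A_j$. Let $\mathrm{MMS}_i^d$ be the maximum, over partitions of $M$ into $d$ sets, of the least $v_i$-value of a set. The *maximin share* is $\mathrm{MMS}_i=\mathrm{MMS}_i^n$. An allocation is *$\rho$-MMS* if $v_i(A_i)\ge\rho\,\mathrm{MMS}_i$ for all $i$.

A deterministic mechanism maps reported valuations to an allocation. It is *truthful* if no agent can ever gain by misreporting. It is (weakly) *group-strategyproof* if no coalition can misreport so that all its members strictly gain.

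A valuation is *strict* if distinct sets have distinct values. A mechanism is *neutral* if, on strict profiles, renaming the goods renames the outcome accordingly. It is *non-bossy* if no agent can change another's bundle without changing her own.

### Previous results

**Deterministic mechanisms.** For additive valuations, the best known truthful guarantee is $1/\lfloor(m-n+2)/2\rfloor$-MMS, due to Amanatidis, Birmpas and Markakis [1]. In their mechanism, $n-1$ agents pick one good each and the last agent takes the rest. Amanatidis, Birmpas, Christodoulou and Markakis [2] proved this optimal for two agents and complete allocations, and ruled out EF1 in that setting.

Babaioff and Manaker Morag [3] proved the same ratio optimal for every $n$, even with disposal, among non-bossy neutral mechanisms. They also showed that an EF1 mechanism of this kind allocates at most $n+1$ goods on strict profiles. They stress that the result of [2] implies no impossibility for three agents, or for two agents with disposal, and they ask for impossibilities under fewer assumptions. Without extra assumptions, the upper bounds we know of are constants; see [4].

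**Equilibria.** These negative results led to the study of fairness at equilibria of manipulable mechanisms. For additive valuations, pure equilibria of Round-Robin are $1/2$-EF1, but no factor above $2/3$ is guaranteed [5]. Amanatidis, Birmpas and Reiffenhäuser [6] study envy-cycle elimination in order to reach subadditive valuations. They show that equilibria may fail to exist, and that with four or more agents an equilibrium may fail every approximation of EF1. They also show that best responses secure $1/n$-MMS.

**Truthfulness in expectation.** For risk-neutral additive agents, Ma, Tao and Wang [7] obtain $1/6$-MMS ex post, improving on [8]. Bu and Tao [9] obtain complete allocations that are EF1 for two agents, and envy-free up to $O(\sqrt n)$ goods in general.

### New results

Truthfulness and EFX alone are trivial if one may discard everything. Our first theorem combines them with a share guarantee that, for fixed $n$, is exponentially better than was known for deterministic truthfulness alone.

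**Theorem 1.** Let $h=\lceil\log_2(m/n)\rceil$ and $L=1+(n-1)h$. There is a deterministic mechanism for monotone valuations with the following properties.

- **(a)** It is group-strategyproof.
- **(b)** Its outcome is EFX.
- **(c)** For each agent $i$ there is a set $Z_i$ of $n-1$ goods such that $M\setminus Z_i$ can be partitioned into at most $L$ sets, each worth at most $v_i(A_i)$ to her. If $v_i$ is subadditive, then
$$v_i(A_i)\ \ge\ \frac{v_i(M\setminus Z_i)}{L}\ \ge\ \frac{\mathrm{MMS}_i}{L}.$$

With EF1 in place of EFX, there is such a mechanism that runs in polynomial time and asks each agent at most $m(h+1)$ non-adaptive value queries.

For two agents the ratio is $1/\lceil\log_2m\rceil$, compared with the optimal $1/\lfloor m/2\rfloor$ for complete allocations.

The factor $n$ in $L$ disappears for other standard benchmarks. If $m>n$, then $L\le nh$, so a subadditive agent gets at least
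$$\frac1h\Big(\frac{v_i(M)}n-\max_g v_i(g)\Big).$$
An additive agent also gets at least $\mathrm{MMS}_i^{2n-1}/h$, because $Z_i$ misses at least $n$ of any $2n-1$ disjoint sets.

**Theorem 2.** For all $\alpha>0$ and $k\ge0$ there is an $m_0$ such that, for every $n\ge2$ and $m\ge m_0$, no deterministic truthful mechanism for additive valuations always guarantees
$$v_i(A_i)\ \ge\ \alpha\,v_i(M)-k\max_g v_i(g)\qquad\text{for } i=1,2. \tag{1}$$
In particular, fix $n\ge2$ and $\rho\in(0,1]$. For large enough $m$, no deterministic truthful mechanism is $\rho$-MMS, even with disposal, and none always outputs a complete EF1 allocation.

Randomization gives a constant-factor guarantee in expectation, while preserving truthfulness for every outcome of the coin flips.

**Theorem 3.** There is a lottery over deterministic mechanisms, each satisfying (a)–(c) with $h=1+\lceil\log_2m\rceil$, with the following properties.

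- **(i)** If $v_i$ is subadditive, then $\mathbb E[v_i(A_i)]\ge v_i(M)/(11n)$.
- **(ii)** Let $\delta>0$ and $0<\varepsilon<1$. If $v_i$ is additive and each good is worth at most $\delta\,v_i(M)/n$, then $v_i(A_i)\ge(1-\varepsilon)v_i(M)/n$ with probability at least $1-ne^{-\varepsilon^2/(2\delta)}$.

With EF1 in place of EFX, the lottery can be run in polynomial time.

For comparison, Kavitha et al. [10] combine partial EFX allocations with half the proportional share in expectation, for subadditive agents and without incentive constraints.

**Theorem 4.** For two additive agents and $m\ge4$, the optimal MMS ratio $\rho_m$ of a deterministic, truthful, neutral mechanism satisfies
$$\frac1{2\lceil\log_2m\rceil}\le\rho_m\le\frac4{H_m-2},\qquad\text{where } H_m=\sum_{x=1}^m\frac1x .$$

Thus the $O(1/m)$ bound of [3] fails once non-bossiness is dropped.

### Ideas used from elsewhere

Our main mechanism is a form of deferred acceptance [11] with cumulative offers [12]. Its incentive proof follows the pattern of the classical blocking lemma [13]; see also [14]. Obtaining partial EFX allocations by passing to smaller envied subsets comes from Chaudhury et al. [15]. Cole, Gkatzelis and Goel [16] discard divisible resources to obtain truthfulness. Using Ramsey's theorem to make an algorithm order-invariant goes back at least to Yao [17].

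The proofs are self-contained, apart from Ramsey's theorem and the Chernoff bound.

## 2. The mechanism

### Hierarchies and claims

A *hierarchy* is a forest of at most $n$ binary trees whose nodes are nonempty sets of goods. The roots partition $M$, each non-singleton node is the disjoint union of its two children, and the leaves are singletons. Any two nodes are therefore nested or disjoint. The *height* is the largest number of non-singleton nodes containing one good.

For Theorem 1, split $M$ into $n$ roots of nearly equal size and halve them recursively. The height is at most $\lceil\log_2(m/n)\rceil$. The analysis applies to any hierarchy of height at most $h$ that is fixed independently of the reports.

We use one of two families of *admissible* bundles.

- **EFX version:** all nonempty subsets of roots.
- **EF1 version:** all nonempty prefixes of nodes, under a fixed order of the goods.

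In both versions every node is admissible. For an admissible $S$, let $\operatorname{node}(S)$ be the smallest node containing $S$.

A *claim* is a pair $(i,S)$ of an agent, its *owner*, and an admissible bundle. Fix an arbitrary linear order on bundles. We say that $(i,S)$ is *below* $(j,T)$, written $(i,S)\prec(j,T)$, if either

- $\operatorname{node}(S)\subsetneq\operatorname{node}(T)$, or
- $\operatorname{node}(S)=\operatorname{node}(T)$ and $(|S|,i,S)$ is lexicographically smaller than $(|T|,j,T)$.

This is a strict partial order with three properties.

- **(O1)** Distinct claims on intersecting bundles are comparable, since their nodes intersect and hence are nested.
- **(O2)** The claims above any given claim form a chain, since their nodes all contain a common node.
- **(O3)** If $S\subsetneq T$ are admissible, then $(i,S)\prec(j,T)$ for all $i,j$.

### The procedure

Each agent's *list* contains all her claims in non-increasing order of reported value. Ties are broken by the fixed order on bundles.

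The procedure maintains the set $P$ of all claims made so far, initially empty. A claim in $P$ is *held* if no claim in $P$ is below it, and *rejected* otherwise. An agent is *free* if she owns no held claim.

> While some free agent has not exhausted her list, the lowest-numbered such agent adds her next claim to $P$.
>
> At the end, each agent receives the bundle of her held claim, or nothing if she has none.

For example, take roots $\{a,b\}$ and $\{c,d\}$, and two additive agents who both value $a,b,c,d$ at $5,2,2,2$. Both claim $\{a,b\}$, and agent 2 is rejected. She then claims $\{a\}$, which displaces agent 1. Agent 1 claims $\{a\}$ and displaces her in turn. Agent 2 ends with $\{c,d\}$, and $b$ is discarded.

The procedure terminates because no claim is made twice. We record four facts.

- **(F1)** Rejected claims stay rejected, as $P$ only grows. An agent makes a claim only when all her earlier claims are rejected. So she can hold only her most recent claim.
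- **(F2)** At every moment, each rejected claim has a held claim below it, since $P$ is finite.
- **(F3)** Held claims are pairwise incomparable. By (O1), their bundles are disjoint.
- **(F4)** If $i$ reports $v_i$, and $S$ is admissible with $v_i(S)>v_i(A_i)$, then $(i,S)$ is made and rejected. Indeed, either it precedes her final held claim, or she ends free and has exhausted her list.

By (F1) and (F3), the output is an allocation.

## 3. Proof of Theorem 1

### (a) Group-strategyproofness

Suppose that a nonempty coalition $D$ misreports and all its members strictly gain. Call the run in which $D$ is truthful the *first run*, and the other the *second run*. Agents outside $D$ have the same lists in both. Let $P$ and $P'$ be the final sets of claims. Let $c_i$ and $c_i'$ be the claims that $i$ holds at the end of the two runs, when they exist. Define
$$W=\{\,i:\ c_i'\text{ exists, and is made and rejected in the first run}\,\}.$$
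By (F4), $D\subseteq W$, so $W$ is nonempty.

**Step 1.** *If $i\in W$, $d\in P$ and $d\prec c_i'$, then the owner $\ell$ of $d$ belongs to $W$.*

This is clear if $\ell\in D$, so assume $\ell\notin D$. Since $c'_i$ is held at the end of the second run, $d\notin P'$. Thus $\ell$ does not reach $d$ in the second run, and she ends it holding a claim $c_\ell'$ that precedes $d$ in her list. In the first run she makes $d$ from the same list. So in that run $c'_\ell$ is made and rejected, and $\ell\in W$.

**Step 2.** *Every $j\in W$ has a final claim $c_j$. Moreover, there is a bijection $f:W\to W$ such that, for $i,j\in W$, we have $c_j\prec c_i'$ if and only if $j=f(i)$.*

For $i\in W$, apply (F2) at the end of the first run to choose an agent $f(i)$ with $c_{f(i)}\prec c_i'$. By Step 1, $f(i)\in W$.

By (O2) and (F3), no claim is below both $c_i'$ and $c_{i'}'$ when $i\ne i'$. Hence $f$ is injective, and so it is a bijection. Now suppose $c_j\prec c'_i$ with $i,j\in W$, and write $j=f(i')$. Then $c_j$ is below both $c'_i$ and $c'_{i'}$, so $i=i'$.

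**Step 3.** Let $j$ be the member of $W$ whose final claim $c_j$ is made last in the first run, and write $j=f(i)$. Consider the moment just before $j$ makes $c_j$.

Agent $i$ has already made $c_i$, or is about to make it if $i=j$. The claim $c_i'$ is one of her earlier claims, so it is already rejected. By (F2), some claim $d\prec c_i'$ is held at this moment.

By Step 1, the owner $\ell$ of $d$ is in $W$. Also $\ell\ne j$, because $j$ is free. By the choice of $j$, agent $\ell$ has already made her final claim, so $d=c_\ell$ by (F1). Step 2 now gives $\ell=f(i)=j$, a contradiction. ∎

### (b) Envy

Let $S\subsetneq A_j$ be admissible, and let $i$ be any agent. By (O3), $(i,S)\prec(j,A_j)$. The latter claim is held at the end, so $(i,S)$ is never made. By (F4), $v_i(S)\le v_i(A_i)$.

In the EFX version, every nonempty subset of $A_j$ is admissible, so the outcome is EFX. In the EF1 version, removing the last good of a nonempty $A_j$ leaves an admissible or empty set, so the outcome is EF1. ∎

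### (c) Shares

**Lemma 5.** For every agent $i$ who reports $v_i$:

1. Among any $n$ pairwise disjoint nodes, some node is worth at most $v_i(A_i)$ to her.
2. $v_i(A_i)$ is at least the value of her $i$-th most valuable single good.

*Proof.* Call a node $J$ *high* if $v_i(J)>v_i(A_i)$. Consider the moment just before $i$ makes her final held claim, or the end of the run if she ends free. At this moment she is free, and her claims on all high nodes have been made and rejected.

By (F2), each high node $J$ has a held claim below $(i,J)$. The bundle of this claim is a nonempty subset of $J$. So disjoint high nodes give distinct held claims. At most $n-1$ claims are held, which proves part 1.

The only claims below $(i,\{g\})$ are the claims $(j,\{g\})$ with $j<i$. So at most $i-1$ singletons are high, which proves part 2. ∎

The inclusion-minimal high nodes are pairwise disjoint, so there are at most $n-1$ of them. Choose a set $Z_i$ of exactly $n-1$ goods that meets each of them. Then $Z_i$ meets every high node.

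Start with the partition of $M$ into roots. While some part is a non-singleton node meeting $Z_i$, replace it by its two children. There are at most $(n-1)h$ replacements, so the final partition has at most $n+(n-1)h$ parts. Exactly $n-1$ of these are the singletons of $Z_i$. The other parts number at most $L$, they partition $M\setminus Z_i$, and none of them is high.

If $v_i$ is subadditive, it follows that $v_i(M\setminus Z_i)\le L\,v_i(A_i)$. Some set of an optimal maximin partition misses $Z_i$, so $v_i(M\setminus Z_i)\ge\mathrm{MMS}_i$.

Finally, each good lies in at most $h+1$ nodes. So the EF1 version has at most $m(h+1)$ admissible bundles, and it makes at most $nm(h+1)$ claims. This completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

The idea is to use Ramsey's theorem to find goods on which the bundles that an agent can obtain depend only on their positions in the other agent's ranking. We then show that, at each of many scales, one of the two agents has only poor options.

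Choose $N$ with $\alpha H_N/2-k\ge1$. Suppose a truthful mechanism satisfies (1), where $m\ge N$. Fix the reports of agents $3,\dots,n$ arbitrarily, and fix a linear order on $M$.

### Menus

Let $S=(s_1,\dots,s_N)$ be a sequence of distinct goods. For $I\subseteq[N]=\{1,\dots,N\}$, write
$$S[I]=\{s_x:x\in I\},\qquad w(I)=\sum_{x\in I}\frac1x .$$
Extend $S$ to a ranking of $M$ by appending the other goods in the fixed order. Let $\lambda_S$ be the strict additive valuation that gives the $p$-th good value $2^{-p}$. A bundle without $s_p$ is worth less than $1-2^{-p}$, so
$$\lambda_S(B)\ge\lambda_S(\{s_1,\dots,s_p\})\quad\Longrightarrow\quad s_p\in B. \tag{2}$$

For $i\in\{1,2\}$, define the *menu* $\mathcal F_i(S)$ as follows. A set $I\subseteq[N]$ belongs to it if, when agent $3-i$ reports $\lambda_S$, some strict additive report gives agent $i$ a bundle containing $S[I]$. Menus are closed under taking subsets.

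**Lemma 6.** For all $i$, $S$ and $X\subseteq[N]$, there is an $I\in\mathcal F_i(S)$ with $I\subseteq X$ and $w(I)\ge\alpha\,w(X)-k$.

*Proof.* Let $u$ be additive, with $u(s_x)=1/x$ for $x\in X$ and value zero on all other goods. Take strict additive valuations converging to $u$, and let agent $i$ report them against $\lambda_S$. Some bundle $B$ is received infinitely often. Taking limits in (1) gives $u(B)\ge\alpha\,w(X)-k$. Put $I=\{x\in X:s_x\in B\}$. ∎

### Making the menus uniform

Ramsey's theorem [18] states that, for all $N,r,t$, every colouring of the $N$-element subsets of a large enough finite set with $r$ colours has a $t$-element set whose $N$-element subsets all have the same colour.

Colour each $N$-element set of goods by the pair $(\mathcal F_2(S),\mathcal F_1(T))$, where $S$ lists the set in increasing order and $T$ lists it in decreasing order. The number of colours is bounded in terms of $N$ alone. So if $m\ge m_0(N)$, there are goods
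$$y_{1-N}<\dots<y_{-1}<y_0<y_1<\dots<y_{N-1}$$
and families $\mathcal F_1,\mathcal F_2$ with the following property. For sequences of $N$ of these goods, $\mathcal F_2(S)=\mathcal F_2$ whenever $S$ is increasing, and $\mathcal F_1(T)=\mathcal F_1$ whenever $T$ is decreasing.

Say that agent $i$ *covers* $x\in[N]$ if some nonempty $I\in\mathcal F_i$ satisfies $\min I\le x\le|I|$.

**Lemma 7.** No $x\in[N]$ is covered by both agents.

*Proof.* Suppose that $I_0\in\mathcal F_2$ and $J_0\in\mathcal F_1$ both witness that $x$ is covered. Put $p=\min I_0$ and $q=\min J_0$. Then $q\le x\le|I_0|$ and $p\le x\le|J_0|$. Passing to subsets, we obtain $I\in\mathcal F_2$ and $J\in\mathcal F_1$ with
$$\min I=p,\quad|I|=q,\qquad\min J=q,\quad|J|=p.$$

We build sequences $S$ and $T$. First set
$$s_j=y_{j-p}\quad(p\le j\le N),\qquad t_j=y_{q-j}\quad(q\le j\le N).$$
In particular, $s_p=t_q=y_0$. Then fill the remaining positions as follows.

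- Let $s_1,\dots,s_{p-1}$ be the goods $t_j$ with $j\in J\setminus\{q\}$, in increasing order. They all precede $y_0$.
- Let $t_1,\dots,t_{q-1}$ be the goods $s_j$ with $j\in I\setminus\{p\}$, in decreasing order. They all follow $y_0$.

Thus $S$ is increasing, $T$ is decreasing, and
$$\{s_1,\dots,s_p\}=T[J],\qquad\{t_1,\dots,t_q\}=S[I]. \tag{3}$$

Let agents 1 and 2 have valuations $\lambda_S$ and $\lambda_T$, respectively. Since $J\in\mathcal F_1(T)$, some report gives agent 1 a bundle containing $\{s_1,\dots,s_p\}$. By truthfulness and (2), her truthful bundle contains $s_p$. Since $I\in\mathcal F_2(S)$, the truthful bundle of agent 2 likewise contains $t_q$. But $s_p=t_q$, a contradiction. ∎

### Conclusion

By Lemma 7, for some $i\in\{1,2\}$ the set $X$ of indices that $i$ does not cover has $w(X)\ge H_N/2$. Lemma 6 gives an $I\in\mathcal F_i$ with $I\subseteq X$ and
$$w(I)\ge\alpha H_N/2-k\ge1.$$
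Let $x=\min I$. Agent $i$ does not cover $x$, so $|I|<x$. Hence $w(I)\le|I|/x<1$, a contradiction. This proves the first statement of Theorem 2.

For the consequences, write $v_{\max}=\max_gv_i(g)$. Build $d$ sets by adding each good to a currently least valuable set. Their final values differ by at most $v_{\max}$, so
$$\mathrm{MMS}_i^d\ge\frac{v_i(M)-(d-1)v_{\max}}d. \tag{4}$$
Thus a guarantee of $\rho\,\mathrm{MMS}_i^d$, for any fixed $d$, implies (1) with $\alpha=\rho/d$ and $k=\rho(d-1)/d$.

Next, suppose a complete allocation satisfies $v_i(A_j)\le v_i(A_i)/\rho+c\,v_{\max}$ for all $j$. Summing over $j$ gives (1) with $\alpha=\rho/n$ and $k=\rho c$. This rules out complete EF1 allocations. It even rules out complete allocations that are $\rho$-approximately envy-free up to any fixed number $c$ of goods. ∎

## 5. Proof of Theorem 3

Put each good independently and uniformly into one of $2n$ buckets $B_1,\dots,B_{2n}$. The roots are the nonempty sets among $B_{2j-1}\cup B_{2j}$, for $j\in[n]$. If both buckets of a root are nonempty, they are its children. Halve each nonempty bucket recursively. This gives a hierarchy of height at most $1+\lceil\log_2m\rceil$ in which every nonempty bucket is a node.

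Renumber the agents uniformly at random and run the mechanism of Section 2. By Section 3, (a)–(c) hold in every realization. Fix an agent with valuation $v$, and let $U$ be the value she receives.

**Part (i).** Let $a_1\ge a_2\ge\cdots$ be her values for single goods. Let $T$ consist of her $n$ best goods, and put $b=a_n$ and $M'=M\setminus T$. By part 2 of Lemma 5,
$$U\ge b\ \text{ always},\qquad \mathbb E[U]\ge\frac{a_1+\dots+a_n}n\ge\frac{v(T)}n. \tag{5}$$
Let $X_j=B_j\cap M'$ and $\mu=\mathbb E[v(X_1)]$. Subadditivity and symmetry give $v(M')\le2n\mu$. It suffices to prove $\mathbb E[U]\ge\mu/5$, because then
$$v(M)\le v(T)+v(M')\le11n\,\mathbb E[U].$$
If $\mu\le3b$, this follows from (5). So assume $\mu>3b$.

Fix $t\ge0$ and let $q=\Pr[v(X_1)>t]$. We claim that
$$q\ge\frac{\mu-t}{\mu+b}. \tag{6}$$
We may assume $q<1$. Reveal the goods of $M'$ one at a time, and add those lying in $X_1$ to a current segment. Whenever the segment's value exceeds $t$, close it and start a new one. A closed segment is worth at most $t+b$, and the final open segment is worth at most $t$.

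When a segment starts, the unrevealed goods are still sampled independently. By monotonicity, the conditional probability that the segment closes is at most $q$. So the expected number of closed segments is at most $q/(1-q)$. By subadditivity,
$$\mu\le t+(t+b)\frac q{1-q}=\frac{t+qb}{1-q},$$
which rearranges to (6).

Let $Y$ be the number of indices $j$ with $v(X_j)>t$. Then $2nq=\mathbb E[Y]\le n+n\Pr[Y\ge n]$. If $Y\ge n$, part 1 of Lemma 5 gives $U>t$. Therefore
$$\Pr[U>t]\ge2q-1\ge\frac{\mu-b-2t}{\mu+b}.$$
Using $U\ge b$ and integrating,
$$\mathbb E[U]\ \ge\ b+\int_b^{(\mu-b)/2}\frac{\mu-b-2t}{\mu+b}\,dt\ =\ b+\frac{(\mu-3b)^2}{4(\mu+b)}\ =\ \frac\mu5+\frac{(\mu-7b)^2+16b^2}{20(\mu+b)}\ \ge\ \frac\mu5 .$$

**Part (ii).** Put $\pi=v(M)/n$; we may assume $\pi>0$. Each value $v(B_{2j-1}\cup B_{2j})$ has mean $\pi$ and is a sum of independent variables in $[0,\delta\pi]$. By the Chernoff bound, it is at most $(1-\varepsilon)\pi$ with probability at most $e^{-\varepsilon^2/(2\delta)}$. A union bound and part 1 of Lemma 5, applied to the $n$ roots, finish the proof. ∎

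## 6. Proof of Theorem 4

**Upper bound.** Suppose a neutral truthful mechanism is $\rho$-MMS. By (4), it satisfies (1) with $\alpha=k=\rho/2$. Follow Section 4 with $N=m$. By neutrality, $\mathcal F_i(S)$ is the same family $\mathcal F_i$ for every ranking $S$ of $M$, so Ramsey's theorem is not needed.

Lemma 7 still holds. Given $I,J,p,q$ as in its proof, take any ranking $S$ and define $T$ as follows.

- Put $s_p$ in position $q$.
- Put the goods of $S[I\setminus\{p\}]$ in positions $1,\dots,q-1$.
- Put $s_1,\dots,s_{p-1}$ in the positions $J\setminus\{q\}$.
- Fill the other positions arbitrarily.

Then (3) holds and $s_p=t_q$, which gives the same contradiction. The conclusion of Section 4 now shows that $\alpha H_m/2-k<1$, that is, $\rho<4/(H_m-2)$.

**A neutral mechanism.** Put $d_0=0$ and $d_j=2^{j-1}$ for $j\ge1$. There are *levels* $j=0,\dots,\lceil\log_2m\rceil$. Even levels belong to agent 1 and odd levels to agent 2. Rank each agent's goods by her reported values, breaking ties by name.

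At level $j$, its owner has a *candidate* bundle. It consists of her best $d_{j+1}-d_j$ goods outside the other agent's top $d_j$ goods, or all such goods if fewer remain. Each agent receives her most valuable candidate, with ties going to the lower level.

*Feasibility.* A level-$j$ candidate lies within its owner's top $d_{j+1}$ goods. Every higher-level candidate of the other agent avoids these goods. The agents use different levels, so their bundles are disjoint.

*Truthfulness and neutrality.* Under any report, an agent receives at most $d_{j+1}-d_j$ goods outside the other's top $d_j$, for one of her levels $j$. Reporting truthfully gives her a best set of this form. On strict profiles, the names of the goods are never used.

*Share.* Let $U$ be an agent's value for her bundle. Let $\sigma_j$ be her total value for her goods with ranks in $(d_j,d_{j+1}]$. If level $j$ is hers, then $U\ge\sigma_j$. For $j\ge1$ we have $\sigma_j\le2\sigma_{j-1}$, and one of the levels $j-1$ and $j$ is hers. Hence $\sigma_j\le2U$ for all $j\ge1$. Some set of her maximin partition misses her top good, so
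$$\mathrm{MMS}\le\sum_{j\ge1}\sigma_j\le2\lceil\log_2m\rceil\,U.\qquad ∎$$

## 7. What remains open

For fixed $n$, the optimal deterministic truthful MMS ratio is $\Omega(1/\log m)$ and tends to zero. The Ramsey argument gives only a very slow rate of decay, and we prove a matching logarithmic bound only for neutral two-agent mechanisms. We do not know whether the factor $n$ in the MMS bound of Theorem 1 is necessary. Our EFX mechanism may take exponential time, unlike the EF1 version. Finally, our results do not decide whether truthfulness in expectation is compatible with complete EF1 allocations for $n\ge3$.
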